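\documentclass{amsart}
\usepackage{amssymb}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\E{\mathcal{E}}
\newcommand\Res{\mathcal{R}}
\newcommand\eps{\varepsilon}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\avg[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Scattering for an energy-supercritical NLS]{Global well-posedness and
scattering for an energy-supercritical non-linear Schr\"odinger equation with
large radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $\eps_0>0$ such that, in dimensions
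$n=3,4$ and for $4-n<b<4-n+\eps_0$, every radial $H^2$ solution of the defocusing
equation $iu_t+\Delta u=|x|^{-b}|u|^2u$ is global and scatters. These equations
are energy-supercritical by a fixed power, and nothing is assumed about the size
of the data or of the critical norm. The main estimate says that the energy in a
ball of radius $R$ about the origin is $O(R^\delta)$, with an exponent $\delta>0$
that does not depend on the solution. This estimate also holds for radial
solutions of the ordinary cubic equation in every dimension $n\geq4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq3$ and $0\leq b\leq2$. This paper concerns the defocusing cubic equation
\begin{equation}\label{nls}
 iu_t+\Delta u=|x|^{-b}|u|^2u,\qquad x\in\R^n,
\end{equation}
which for $b>0$ is known as the inhomogeneous non-linear Schr\"odinger equation.
A \emph{solution} on a time interval $I$ will mean a function
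$u\in C(I;H^2)\cap C^1(I;L^2)$ obeying \eqref{nls}. Solutions conserve the mass
$\|u(t)\|_{L^2}^2$ and the energy\footnote{The non-linearity equals
$iu_t+\Delta u$ and so lies in $C(I;L^2)$. Together with the convexity of the
potential energy, this justifies differentiating the energy in time.}
$$\int_{\R^n}\frac12|\nabla u|^2+\frac14|x|^{-b}|u|^4\,dx.$$
The symmetry $u\mapsto\lambda^{-(2-b)/2}u(t/\lambda^2,x/\lambda)$ preserves the
$\dot H^{s_c}$ norm, where
$$s_c:=1+\frac{n+b-4}{2}.$$
Thus \eqref{nls} is energy-critical if $n+b=4$ and \emph{energy-supercritical} if
$n+b>4$.

The critical case is well understood. For $(n,b)=(4,0)$, radial solutions scatter
by the work of Bourgain \cite{bourgain} (see also Grillakis \cite{grillakis} for
the quintic equation in three dimensions). Tao \cite{tao} gave a proof that needs
no induction on energy and yields exponential bounds, and Ryckman and Visan
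\cite{rv} removed the symmetry assumption. For $(n,b)=(3,1)$, Park \cite{park}
adapted Tao's argument to radial data; for general data see \cite{yzl}.

In the supercritical case the conserved quantities give progressively weaker
control at small scales. Bourgain \cite{bourgain-problems} conjectured that
defocusing equations of power type should nevertheless be globally well-posed.
This is now known to fail in general, even for smooth radial data. Merle,
Rapha\"el, Rodnianski and Szeftel \cite{mrrs} constructed blowup for four pairs of
dimension and power, including \eqref{nls} with $b=0$ and $n=8,9$. Buck,
Carballeira, G\'omez-Serrano and Shi \cite{bcgs} recently did so for certain
powers in dimensions three, four and five. Moreover, Tao \cite{tao-system} showed
that at every supercritical power some defocusing \emph{system} blows up. A
positive result must therefore use more than scaling and the usual conservation
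laws.

The positive results known to us are of the following kinds. One may assume that
the critical norm stays bounded, as in \cite{kv}, \cite{bulut}; for \eqref{nls}
with $n=4$ and $b>0$ this is the theorem of Liu and Xu \cite{liu-xu}, which is the
closest earlier result to ours. One may restrict to special large data, such as
the outgoing data of \cite{bdsw}. One may take a non-linearity which is
supercritical only by an iterated logarithm \cite{roy}. Finally, one may let the
exponent approach the critical one as the data grow, as Colombo and Haffter
\cite{ch} do for the wave equation. This leaves open whether an equation which is
supercritical by a fixed power can be regular for all radial data. We show that
it can.

\begin{theorem}\label{main}
There is an absolute constant $\eps_0>0$ with the following property. Let
$n\in\{3,4\}$ and $4-n<b<4-n+\eps_0$. Then for every radial $u_0\in H^2(\R^n)$
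there is a unique solution $u$ of \eqref{nls} on $\R$ with $u(0)=u_0$. It obeys
$$\sup_{t\in\R}\|u(t)\|_{H^2}\leq C\exp(C\|u_0\|_{H^2}^C)$$
with $C=C(n,b)$, and there exist $u_\pm\in H^2$ such that
$\|u(t)-e^{it\Delta}u_\pm\|_{H^2}\to0$ as $t\to\pm\infty$.
\end{theorem}

In particular the critical norm is bounded, so for these exponents and data the
hypothesis of \cite{liu-xu} is automatic. The constant $\eps_0$ is small and we
have not computed it; the point is that it does not depend on $u_0$.

Theorem \ref{main} follows from an \emph{a priori} estimate which is valid much
further into the supercritical range. Write
$$N(f):=\|f\|_{H^2}^2+\||x|^{-b}|f|^3\|_{L^2}^2.$$

\begin{theorem}\label{morrey}
For each $n\geq3$ there exist $0<\delta\leq1/8$ and $C>0$, depending only on $n$,
such that the following holds. If $0\leq b\leq2$, $n+b\geq4$, and $u$ is a radial
solution of \eqref{nls} on $[0,T]$, then
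$$\int_{|x|\leq R}|\nabla u(t,x)|^2+|x|^{-b}|u(t,x)|^4\,dx\leq C\,N(u(0))\,R^\delta$$
for all $0\leq t\leq T$ and $R>0$.
\end{theorem}

This bound is subcritical as soon as $n+b-4<\delta$. When $b=0$ and $n\geq5$ we
do not obtain regularity, which is false for $n=8,9$. There Theorem \ref{morrey}
says that no energy concentrates at the origin, even at a blowup time.

Our starting point is the argument of \cite{tao}. There one uses Duhamel's
formula to trace the solution back to the end of the time interval. The free wave
is negligible, and the contribution of the non-linearity is smoother than the
energy bound alone would suggest. Hence a bubble of concentration cannot be much
smaller than the time interval it occupies. The Morawetz inequality and local
mass conservation then force the solution to leave energy behind at many scales.

We follow this plan, but we need the energy left behind to be a \emph{fixed
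fraction} of the energy present, however large the latter is in scale-invariant
units. The decay $R^\delta$ then results much as in Widman's hole-filling method
\cite{widman}. This requirement rules out Strichartz estimates and perturbation
theory, which lose powers of the scale-invariant energy. Instead we associate to
each radius $R$ a speed $V(R)$, which is the sound speed of a fluid filling the
ball of radius $R$ with the largest permitted energy. We prove that very little
energy travels \emph{towards} the origin at speeds much larger than $V(R)$
(Proposition \ref{incoming}). To do so we trace the incoming waves back to time
zero; the separation of incoming from outgoing radial waves is in the spirit of
\cite{tao-focusing}. No corresponding smallness is claimed for outgoing waves.

The difficulty is that the non-linear term met along the way appears to be too
large by the unbounded factor $RV(R)$. However, in an annulus a radial solution
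of \eqref{nls} solves the one-dimensional cubic equation up to terms of size
$1/R$, and that equation is completely integrable \cite{zs}. Its local
conservation laws show that the dangerous term is a divergence, up to errors
which gain regularity (Lemma \ref{technical}). Conservation laws depending on a
spectral parameter have been used extensively in one dimension, notably by Koch
and Tataru \cite{kt} and by Harrop-Griffiths, Killip and Visan \cite{hkv}, who
derive local smoothing from their microscopic form; see also \cite{klaus} for the
Riccati formulation. The identities we use are classical. What is needed here is
a version with forcing which is uniform in the amplitude.

Once incoming energy is known to have essentially finite speed, energy which is
concentrated near the origin must have been nearby for some time. If almost none
of it has been left behind, then local mass conservation shows that it carries
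almost no mass, and this contradicts the virial identity.

\section{Notation and basic estimates}

Until Section \ref{main-sec}, we assume $0\leq b\leq2$ and $n+b\geq4$, and we
write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$ with $C$ depending only on $n$.
We write $X\sim Y$ if $X\lesssim Y\lesssim X$. The Fourier transform on $\R$ is
unitary, $D:=-i\partial_r$, and $\langle f,k\rangle:=\int f\bar k$. A
\emph{cutoff at scale $\rho$} is a smooth function $\beta$ supported in
$\{r\sim\rho\}$ with $|\partial_r^i\beta|\lesssim_i\rho^{-i}$ for all $i\geq0$.

\subsection{Reduction to the half-line}

Let $u$ be a radial solution, and put
$$r:=|x|,\quad w:=2^{-1/2}r^{(n-1)/2}u,\quad \nu:=n-1+b,\quad g:=r^{-\nu},\quad
a:=\tfrac{(n-1)(n-3)}4 .$$
Thus $3\leq\nu\leq n+1$ and $a\geq0$. With primes denoting $r$-derivatives,
\begin{equation}\label{weq}
 iw_t+w''=(ar^{-2}+2g|w|^2)w,\qquad w(t,0)=0 .
\end{equation}
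We extend $w$ by zero to $r<0$. Define
\begin{gather*}
 e:=|w'|^2+ar^{-2}|w|^2+g|w|^4,\qquad j:=\Im(\bar ww'),\\
 E(t,R):=\int_0^Re\,dr,\qquad M(t,R):=\int_0^R|w|^2\,dr .
\end{gather*}
The energy of $u$ is a constant multiple of $E(t,\infty)$. By Hardy's inequality,
the left-hand side in Theorem \ref{morrey} is $O(E(t,R))$. By Cauchy--Schwarz,
\begin{equation}\label{hardy}
 |w(t,r)|^2\leq rE(t,r),\qquad
 M(t,R)\leq\min\big(R^2E(t,R),\,R^{(\nu+1)/2}E(t,R)^{1/2}\big).
\end{equation}

To localize the quantity $N(u(t))$, set
$$N_\rho(t):=\int_{r\sim\rho}(1+r^{-1/2})(e+r^{-2}|w|^2)+g^2|w|^6\,dr
+\int_{|x|\sim\rho}|\Delta u|^2\,dx .$$
Hardy's inequality bounds $|x|^{-1/4}\nabla u$ and $|x|^{-5/4}u$ in $L^2$ by
$\|u\|_{H^2}$. Using Cauchy--Schwarz for the quartic term, we obtain
\begin{equation}\label{data}
 \sum_{\rho\in2^\Z}N_\rho(t)\lesssim N(u(t)),\qquad
 E(t,R)\lesssim\min(1,R^{1/2})N(u(t)).
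\end{equation}
Since $w''=ar^{-2}w+2^{-1/2}r^{(n-1)/2}\Delta u$, interpolation between $\dot H^1$
and $\dot H^2$ gives, for any cutoff $\beta$ at scale $\rho$,
\begin{equation}\label{data-2}
 \|\beta w\|_{\dot H^1}^2+\|\beta w\|_{\dot H^{5/4}}^2\lesssim N_\rho(t),\qquad
 \|\beta w'\|_{\dot H^{1/2}}^2\lesssim(1+\rho^{-1/2})N_\rho(t).
\end{equation}

\subsection{Local conservation laws}

From \eqref{weq} we have, in the sense of distributions on $r>0$,
\begin{align}
 \partial_t|w|^2+2j'&=0,\label{mass}\\
 \partial_tj+\big(2|w'|^2-\tfrac12(|w|^2)''+g|w|^4\big)'
 &=\nu r^{-1}g|w|^4+2ar^{-3}|w|^2,\label{momentum}\\
 \partial_te+2\big(\Im(\bar w'w'')+(ar^{-2}+2g|w|^2)j\big)'&=0.\label{energy}
\end{align}
As the total mass and energy are conserved, \eqref{mass} and \eqref{energy} may be
tested against weights which are constant near the origin. We may also test
\eqref{momentum} against weights equal to $r$ near the origin, because truncating
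such a weight at $r\sim\eps$ produces errors of size $O(E(t,2\eps))$.

Let $\omega$ be a bump function which equals $1$ on $[0,R]$ and vanishes for
$r\geq2R$. By \eqref{mass} and Cauchy--Schwarz, the time derivative of
$\|\omega w\|_{L^2}$ is $O(E(t,2R)^{1/2}/R)$. Hence, as in \cite[\S2.2]{tao},
\begin{equation}\label{mass-conserv}
 M(t_1,R)^{1/2}\leq M(t_2,2R)^{1/2}+C\frac{|t_1-t_2|}R\sup_tE(t,2R)^{1/2}.
\end{equation}
From \eqref{momentum} we obtain the localized virial inequality
\begin{equation}\label{virial}
 \partial_t\int r\omega j\,dr\geq2E(t,R)-C\int_R^{2R}e+R^{-2}|w|^2\,dr .
\end{equation}

\subsection{Symbol calculus}\label{calculus}

Let $\rho,\kappa>0$ with $h:=(\kappa\rho)^{-1}\lesssim1$. A \emph{symbol at scale
$(\rho,\kappa)$} is a function $\psi(r,\xi)$ supported in
$\{r\sim\rho,\ |\xi|\sim\kappa\}$ with
$|\partial_r^i\partial_\xi^l\psi|\lesssim_{i,l}\rho^{-i}\kappa^{-l}$. We let
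$\psi(r,D)$ be its standard quantization, with $D$ acting first. Let $\Psi$ be the
class of operators which differ from some such $\psi(r,D)$ by an operator of norm
$O_l(h^l)$ on $L^2$ for every $l$.

After rescaling $r$ by $\rho$ this is the usual semiclassical calculus, and we use
the following facts from \cite[Chapter 4]{zworski}. Consider a product of cutoffs
at scale $\rho$ and multipliers $m(D/\kappa)$, $m\in C_c^\infty(\R\setminus\{0\})$,
with at least one factor of each type. It lies in $\Psi$, and reordering the
factors changes it by an element of $h\Psi$. If two of the cutoffs have supports
at distance $\gtrsim\rho$, it has norm $O_l(h^l)$. Every $S\in\Psi$ is bounded on
$L^2$ and equals $\tilde PS\tilde P+O_l(h^l)$, where $\tilde P$ is a smooth
projection to frequencies $|\xi|\sim\kappa$. Finally, the sharp G{\aa}rding
inequality states that $\Re\langle\psi(r,D)v,v\rangle\geq-Ch\|v\|_{L^2}^2$ if
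$\psi\geq0$.

If $v$ is supported in $\{r\sim\rho\}$ and $1\leq s\leq3/2$, then
$\|v\|_{L^2}\lesssim\rho^s\|v\|_{\dot H^s}$. For such $v$ we therefore have
\begin{gather}
 \|Sv\|_{L^2}\lesssim\kappa^{-s}\|v\|_{\dot H^s},\qquad
 |\langle Sv,v\rangle|\lesssim\kappa^{-2s}\|v\|_{\dot H^s}^2
 \qquad(S\in\Psi),\label{psi}\\
 \Re\langle\psi(r,D)v,v\rangle\geq-Ch\kappa^{-3}\|v\|_{\dot H^{3/2}}^2
 \qquad(\psi\geq0).\label{garding}
\end{gather}

\section{Proof of Theorem \ref{morrey}}

Fix $u$ and $T$, and write $N_0:=N(u(0))$. We use three constants, depending only
on $n$ and chosen in this order: a small $\eta>0$, a large $L$, and a small
$0<\delta\leq1/8$. Implied constants do not depend on them. Define
$$A:=\sup_{0\leq t\leq T}\ \sup_{R>0}R^{-\delta}E(t,R),$$
which is finite by \eqref{data}. It suffices to show $A\leq N_0/(\eta\delta)$, so
we assume for contradiction that
\begin{equation}\label{large}
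 N_0<\eta\delta A .
\end{equation}
It is essential that no implied constant below depends on $A$.

To each radius $R$ we attach an energy, a speed and a time:
$$\E(R):=AR^\delta,\qquad V(R):=\max\big(R^{-1},\E(R)^{1/4}R^{-(\nu+1)/4}\big),
\qquad\tau(R):=R/V(R).$$
Each of these changes by a bounded factor when $R$ is doubled. From the
definitions and \eqref{hardy},
\begin{equation}\label{scales}
 \begin{gathered}
 E(t,R)\leq\E(R),\qquad M(t,R)\leq\E(R)/V(R)^2,\qquad\tau(R)\leq R^2,\\
 R^{-\nu}\E(R)\leq RV(R)^4,\qquad V(R')\leq(R/R')^{3/4}V(R)\quad(R'\geq R).
 \end{gathered}
\end{equation}
When no argument is shown, $\E,V,\tau$ are evaluated at the radius called $\rho$.
All time intervals are contained in $[0,T]$.

We begin with a localized form of the one-dimensional interaction Morawetz
inequality of \cite{pv}, \cite{cgt}.

\begin{lemma}\label{six}
If $|I|\lesssim\tau(\rho)$, then
$\int_I\int_{r\sim\rho}g^2|w|^6\,drdt\lesssim\rho V\E$.
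\end{lemma}

\begin{proof}
Let $\beta\geq0$ be a cutoff at scale $\rho$ equal to $1$ on the annulus in
question. Put $\mu:=|w|^2$, $\mathcal M(t,r):=\int_0^r\beta\mu$ and
$M_0:=\E/V^2$, and let $\Theta:=2|w'|^2-\frac12\mu''+g\mu^2$. By \eqref{mass},
$\partial_t\mathcal M=-2\beta j+2\int_0^r\beta'j$. The right-hand side of
\eqref{momentum} is non-negative, so
$$\partial_t\int\beta\mathcal Mj\geq\int\beta^2(\mu\Theta-2j^2)
+\int\beta'\mathcal M\Theta+2\int\beta j\Big(\int_0^r\beta'j\Big).$$
On $[0,C\rho]$ we have $\mathcal M\lesssim M_0\leq\rho^2\E$ and
$\|j\|_{L^1}+\|\mu'\|_{L^1}+\|\mu\|_{L^\infty}\lesssim(M_0\E)^{1/2}$. We integrate
the two terms containing $\mu''$ by parts once, and discard the non-negative
quantities $\mu|w'|^2-j^2$ and $(\mu')^2$. Every term containing a derivative of
$\beta$ is $O(M_0\E/\rho)$. Therefore
$$\int_I\int\beta^2g\mu^3\lesssim M_0^{3/2}\E^{1/2}+\tau M_0\E/\rho\lesssim\E^2/V^3 .$$
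Now multiply by $\rho^{-\nu}$ and use \eqref{scales}.
\end{proof}

Next we introduce a local smoothing norm. Fix a smooth $\chi$ which is positive
on $(1,4)$, vanishes elsewhere, and has $\int\chi^2=1$. Put
$\chi_\rho(r):=\chi(r/\rho)$ and
$$Z^\pm(\rho,I):=\frac1\rho\int_I\int_{\pm\xi>0}|\xi|\,
|\widehat{\chi_\rho w'}(t,\xi)|^2\,d\xi dt .$$
Up to lower order terms and a factor of $2$, $Z^+$ and $Z^-$ are the outgoing and
incoming fluxes of energy through the annulus. Let $B\geq1$ be the least number
such that
$$Z^+(\rho,I)+Z^-(\rho,I)\leq B\E(\rho)\quad\text{whenever }\rho>0,\ |I|\leq\tau(\rho).$$
This number is finite by \eqref{data-2} and the bound $|I|\leq\min(\rho^2,T)$. We
will show later that $B\lesssim1$.

For any cutoff $\beta$ at scale $\rho$ and any $|I|\lesssim\tau(\rho)$ we have
\begin{equation}\label{smoothing}
 \int_I\|\beta w\|_{\dot H^{3/2}}^2\,dt\lesssim B\rho\E .
\end{equation}
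Indeed, $(\beta w)'$ is the sum of $\beta'w$ and $O(1)$ terms
$\tilde\beta\chi_{\rho'}w'$, with $\rho'\sim\rho$ and $\tilde\beta$ a cutoff. We have
$\|\tilde\beta k\|_{\dot H^{1/2}}^2\lesssim\|k\|_{\dot H^{1/2}}^2+\rho^{-1}\|k\|_{L^2}^2$,
and the lower order terms contribute $O(\tau\E/\rho)=O(\rho\E)$.

The following lemma on the one-dimensional equation is the only place where
integrability enters. Its proof is independent of the rest of the paper and is
given in the Appendix. Unless a time is indicated, norms are over $J\times\R$.

\begin{lemma}\label{technical}
Let $m\in C_c^\infty(\R\setminus\{0\})$, $0<h,\lambda\lesssim1$, $\Omega>0$ and
$J=[t_0,t_2]$. Let $v\in C(J;H^2(\R))\cap C^1(J;L^2(\R))$ and
$f,f^\sharp\in C(J;L^2(\R))$ be compactly supported, with
$$v_t=i(v''-2|v|^2v)+f+f^\sharp .$$
Assume that $\|v\|_{L^6}^6\lesssim\lambda\Omega$, that
$\|f^\sharp\|_{L^2}^2\lesssim\Omega$, and that
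$$\|k\|_{L^2_t\dot H^{1/2}_x}^2+\|k\|_{L^{18/7}}^{18/7}\lesssim\Omega
\qquad\text{for }k=v'\text{ and for }k=f/h .$$
Let $\varphi$ be a Lipschitz function with $|\varphi|\lesssim1$,
$|\varphi_t|+|\varphi_x|\lesssim h$ and $\varphi(t_2)=0$, whose spatial support is at
distance $\gtrsim1/h$ from that of $f^\sharp$. Then
$$\Big|\int_J\int\varphi\,\big(|v|^2\bar v\,m(D)v-\bar v\,m(D)(|v|^2v)\big)\,dxdt\Big|
\lesssim_m h\lambda^{1/3}\Omega+\mathcal B,$$
where $\mathcal B:=0$ if $\varphi(t_0)=0$, and otherwise
$$\mathcal B:=\min\big(\|v(t_0)\|_{L^4}^4,\
\|v(t_0)\|_{L^6}^3\|v'(t_0)\|_{L^2}+\|v(t_0)\|_{L^6}^6\big).$$
\end{lemma}

We use this to show that the energy at frequencies well above $V$ is
approximately transported by the free flow. For a symbol $\psi$ write
$$Q[\psi](t):=\Re\langle\psi(r,D)w(t),w(t)\rangle .$$
Suppose that $\psi$ is at scale $(\rho,\kappa)$, and that the cutoff $\beta$ equals
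$1$ within distance $c\rho$ of its spatial support. The kernel of $\psi(r,D)$ is
$O_l(\kappa(1+\kappa|r-r'|)^{-l})$, and $|w(t,r')|^2\leq r'\E(r')$. Hence
\begin{equation}\label{tail}
 Q[\psi]=\Re\langle\psi(r,D)\beta w,\beta w\rangle+O(h^{10}\rho^2\E).
\end{equation}
The errors in \eqref{garding} and \eqref{tail}, and those given by \eqref{psi} for
operators in $h\Psi$, will be handled by the following consequence of
\eqref{smoothing}: if $|I|\lesssim\tau$, then
\begin{equation}\label{errors}
 \frac{\kappa^3}\rho\int_Ih\kappa^{-3}\|\beta w\|_{\dot H^{3/2}}^2
 +h^{10}\rho^2\E\,dt\lesssim hB\E .
\end{equation}
Note that $h=(\kappa\rho)^{-1}\leq V/\kappa$.

Fix a smooth $p\geq0$ supported in $[-2,-1/2]$ with
$\sum_{\kappa\in2^\Z}p(\xi/\kappa)=1$ for $\xi<0$, and let $m(\xi):=|\xi|^3p(\xi)$.

\begin{proposition}\label{transport}
Let $\kappa\gtrsim V(\rho)$ and $J=[t_0,t_2]$ with $|J|\lesssim\tau(\rho)$. Let
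$\phi(t,r)$ be real and Lipschitz in $t$, and suppose that $\phi$ and
$\frac\rho\kappa\phi_t$ are cutoffs at scale $\rho$, uniformly in $t$. Assume that
$\phi(t_2)=0$, and that either $\phi(t_0)=0$ or $t_0=0$. Then
$$\kappa^2\Big|\int_JQ\big[(\phi_t+2\xi\phi_r)m(\xi/\kappa)\big]\,dt\Big|
\lesssim(V/\kappa)^{1/3}B\E+\kappa^{-\delta}N_\rho(0).$$
\end{proposition}

\begin{proof}
Put $\lambda:=V/\kappa$, so that $h\leq\lambda\lesssim1$. Let $\beta$ be a real cutoff
at scale $\rho$ which equals $1$ within distance $c\rho$ of the spatial support of
$\phi$. Write $\tilde w:=\beta w$, $P:=m(D/\kappa)$ and
$S:=\frac12(\phi P+P\phi)$. We have
$$\tilde w_t=-iD^2\tilde w-iar^{-2}\tilde w-i(2\beta'w'+\beta''w)-2i\beta g|w|^2w$$
and $i[D^2,\phi]=2\phi_rD-i\phi_{rr}$. Therefore
\begin{equation}\label{derivative}
\begin{split}
 \partial_t\langle S\tilde w,\tilde w\rangle
 ={}&\Re\langle(\phi_t+2\phi_rD)P\tilde w,\tilde w\rangle
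 +\Im\langle\phi_{rr}P\tilde w,\tilde w\rangle
 +2\Im\langle ar^{-2}\tilde w,S\tilde w\rangle\\
 &+2\Im\langle2\beta'w'+\beta''w,S\tilde w\rangle
 +4\Im\langle\beta g|w|^2w,S\tilde w\rangle .
\end{split}
\end{equation}
We multiply by $\kappa^2$ and integrate over $J$. The left-hand side contributes
only if $t_0=0$, and then \eqref{psi} and \eqref{data-2} bound it by
$\min(1,\kappa^{-1/2})N_\rho(0)\leq\kappa^{-\delta}N_\rho(0)$.

By \eqref{tail} and \eqref{errors}, the first term on the right gives the quantity
to be estimated, up to $O(hB\E)$. The second and third terms are quadratic forms
of operators in $\rho^{-2}\Psi=\frac\kappa\rho h\Psi$, so they also give $O(hB\E)$.
In the fourth term the derivatives of $\beta$ are supported away from $\phi$, and
we get $O(\kappa^2\tau h^{10}\E)=O(h\E)$.

It remains to treat the last term. Put $\alpha:=\beta g^{1/2}$, $v:=\alpha w$ and
$\varphi:=(r/\rho)^\nu\phi$. We replace $\beta g|w|^2w$ by
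$\beta^3g|w|^2w=g^{-1/2}|v|^2v$, and commute the factors $g^{-1/2}$ through $P$.
Both steps introduce operators in $h\Psi$ acting on $\tilde w$. By \eqref{psi},
Lemma \ref{six} and \eqref{smoothing}, the resulting errors are
$$\lesssim\kappa^2h\kappa^{-3/2}(\rho V\E)^{1/2}(B\rho\E)^{1/2}\leq\lambda^{1/2}B\E .$$
What is left is
\begin{equation}\label{quartic}
 -2\kappa^2\rho^\nu\,\Im\int_J\int\varphi\,\big(|v|^2\bar vPv-\bar vP(|v|^2v)\big)\,drdt .
\end{equation}
By \eqref{weq}, $v$ solves the equation in Lemma \ref{technical} with
$$f:=-i(2\alpha'w'+\alpha''w+ar^{-2}\alpha w),\qquad
f^\sharp:=-2i(1-\beta^2)\alpha g|w|^2w .$$
The function $f^\sharp$ is supported at distance $\gtrsim\rho$ from $\varphi$. Both
$v'$ and $\rho f$ have the form $\rho^{-\nu/2}((\beta_1w)'+\rho^{-1}\beta_2w)$ with
cutoffs $\beta_1,\beta_2$ at scale $\rho$.

Now rescale $v$ to $\kappa^{-1}v(t/\kappa^2,x/\kappa)$, and set
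$\Omega:=\kappa^{-2}\rho^{1-\nu}B\E$. For each cutoff $\beta_1$, let $v_1$ denote the
function $\rho^{-\nu/2}\beta_1w$ rescaled in the same way. Lemma \ref{six} and
\eqref{smoothing} become
$$\|v_1\|_{L^6}^6\lesssim\lambda\Omega,\qquad\|v_1\|_{L^2_t\dot H^{3/2}_x}^2\lesssim\Omega .$$
The Gagliardo--Nirenberg inequality and H\"older's inequality in time then give
$$\|v_1'\|_{L^{18/7}}\lesssim\|v_1\|_{L^6}^{1/3}\|v_1\|_{L^2_t\dot H^{3/2}_x}^{2/3}
\lesssim\Omega^{7/18}.$$
As $v_1$ is supported in an interval of length $O(1/h)$, Poincar\'e's inequality
shows that $hv_1$ obeys the same $L^{18/7}$ and $L^2_t\dot H^{1/2}_x$ bounds as
$v_1'$. Also, the rescaled $f^\sharp$ has squared $L^2$ norm $O(\lambda\Omega)$ by
Lemma \ref{six}, and the rescaled $\varphi$ has first derivatives $O(h)$. So Lemma
\ref{technical} applies, and \eqref{quartic} is
$$\lesssim\kappa^3\rho^\nu(h\lambda^{1/3}\Omega+\mathcal B)
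\lesssim\lambda^{1/3}B\E+\min(1,\kappa^{-1}+\kappa^{-2})N_\rho(0).$$
The last term is $O(\kappa^{-\delta}N_\rho(0))$.
\end{proof}

We can now trace the incoming waves back to time zero.

\begin{proposition}\label{incoming}
Let $\rho>0$, $0<\sigma\leq1\leq K$ and $|I|\leq\sigma\tau(\rho)$. Then
$$Z^-(\rho,I)\lesssim(K\sigma+K^{-1/3}B+\eta)\,\E(\rho).$$
\end{proposition}

\begin{proof}
Write $I=[t_1,t_2]$, and decompose $Z^-=\sum_{\kappa\in2^\Z}Z_\kappa$ using the
multipliers $p(\xi/\kappa)$. The terms with $\kappa<KV$ add up to
$O(\rho^{-1}KV|I|\E)=O(K\sigma\E)$. For $\kappa\geq KV$ we claim that
\begin{equation}\label{claim}
 Z_\kappa\lesssim(V/\kappa)^{1/3}B\E+\kappa^{-\delta}N_0 .
\end{equation}
This suffices, because $V\geq1/\rho$ and \eqref{large} give
$\sum_{\kappa\geq KV}\kappa^{-\delta}N_0\lesssim\delta^{-1}\rho^\delta N_0\leq\eta\E$.

Fix $\kappa\geq KV$. By Section \ref{calculus}, \eqref{tail} and \eqref{errors},
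\begin{equation}\label{zq}
 Z_\kappa=\frac{\kappa^3}\rho\int_IQ[\chi_\rho^2\,m(\xi/\kappa)]\,dt+O(hB\E).
\end{equation}
We construct a weight adapted to the backward trajectories of these waves. Let
$\Phi_1$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1/2]$ and to $1$ on
$[8,\infty)$, with $\Phi_1,\Phi_1'>0$ on $[1,4]$. Let $\Phi_2$ be smooth and
non-increasing, equal to $1$ on $(-\infty,8]$ and to $0$ on $[9,\infty)$. For
$0\leq t\leq t_2$ set
\begin{gather*}
 R_1(t):=\rho+\tfrac\kappa{16}(t_1-t)_+,\qquad R_2(t):=\rho+\kappa(t_2-t),\\
 \theta(t):=\min\big(1,\kappa(t_2-t)/\rho\big),\qquad
 \phi(t,r):=\theta(t)\,\Phi_1(r/R_1(t))\,\Phi_2(r/R_2(t)).
\end{gather*}
On the support of $m(\xi/\kappa)$ we have $-4\kappa\leq2\xi\leq-\kappa$. There,
\begin{align*}
 (\partial_t+2\xi\partial_r)\Phi_1(r/R_1)
 &=\frac{\Phi_1'}{R_1}\Big(2\xi+\frac r{R_1}|\dot R_1|\Big)\leq-\frac{\kappa\Phi_1'}{2R_1},\\
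 (\partial_t+2\xi\partial_r)\Phi_2(r/R_2)
 &=\frac{\Phi_2'}{R_2}\Big(2\xi+\frac{\kappa r}{R_2}\Big)\leq0 .
\end{align*}
If $t\in I$ and $\rho\leq r\leq4\rho$, then $R_1=\rho$, the factor $\Phi_2$ equals $1$,
and either $\theta=1$ or $\dot\theta=-\kappa/\rho$. So for a small absolute $c>0$,
$$\psi:=\Big(-\phi_t-2\xi\phi_r-c\,\frac\kappa\rho\,1_I(t)\chi_\rho^2\Big)m(\xi/\kappa)\geq0 .$$

Let $\sum_{\rho'\in2^\Z}\zeta_{\rho'}=1$ be a partition of unity on $(0,\infty)$ by
non-negative cutoffs at scale $\rho'$. Only finitely many $\rho'$ meet the support
of $\phi$, and they all satisfy $\rho'\gtrsim\rho$. In particular
$\kappa\gtrsim V(\rho')$. Since $r\geq R_1/2$ on the support of $\phi$, the functions
$\zeta_{\rho'}\phi$ and $\zeta_{\rho'}\psi$ vanish unless $t$ lies in
$$J_{\rho'}:=[\max(0,t_1-C\rho'/\kappa),t_2].$$
This interval has length at most $\tau(\rho)+C\rho'/\kappa\lesssim\tau(\rho')$. The
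derivatives of $\Phi_i(r/R_i)$ are supported where $r\sim R_i$, and
$\dot\theta\Phi_1\Phi_2$ is supported where $r\sim\rho$. Hence $\zeta_{\rho'}\phi$
satisfies the hypotheses of Proposition \ref{transport} at scale $\rho'$, and
$\zeta_{\rho'}\psi$ is $\kappa/\rho'$ times a non-negative symbol at scale
$(\rho',\kappa)$. From \eqref{garding}, \eqref{tail} and \eqref{errors} we get
$$\kappa^2\int_0^{t_2}Q[\zeta_{\rho'}\psi]\,dt\geq-C(\kappa\rho')^{-1}B\E(\rho').$$
We sum this over $\rho'$. We also apply Proposition \ref{transport} to each
$\zeta_{\rho'}\phi$ and sum, noting that $Q$ is linear in the symbol and that
$\sum\zeta_{\rho'}\phi=\phi$. With \eqref{data}, this yields
$$\frac{\kappa^3}\rho\int_IQ[\chi_\rho^2\,m(\xi/\kappa)]\,dt
\leq C\sum_{\rho'\gtrsim\rho}\Big(\frac{V(\rho')}\kappa\Big)^{1/3}B\E(\rho')
+C\kappa^{-\delta}N_0 .$$
By \eqref{scales}, the summand is $O((\rho/\rho')^{1/4-\delta}(V/\kappa)^{1/3}B\E)$.
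Since $\delta\leq1/8$, we may sum, and \eqref{claim} follows from \eqref{zq}.
\end{proof}

As a consequence, a ball cannot acquire much energy in a short time unless that
energy was already nearby.

\begin{corollary}\label{speed}
If $\rho>0$ and $0\leq t_2-t_1\leq\eta^4\tau(\rho)$, then
$$E(t_2,\rho)\leq E(t_1,4\rho)+C\eta\,\E(\rho).$$
\end{corollary}

\begin{proof}
Let $I=[t_1,t_2]$ have length at most $\sigma\tau$, where $\sigma\leq1$. We test
\eqref{energy} against $\omega_\rho(r):=\rho^{-1}\int_r^\infty\chi_\rho^2$, which equals
$1$ for $r\leq\rho$ and $0$ for $r\geq4\rho$. We have
$\int\chi_\rho^2\Im(\bar w'w'')=\int\xi|\widehat{\chi_\rho w'}|^2$. By Lemma \ref{six}
and \eqref{scales}, the remaining part of the flux is bounded by
$$\frac1\rho\int_I\int\chi_\rho^2\,(r^{-2}|w|+g|w|^3)|w'|
\lesssim\sigma\E+\rho^{-1}(\rho V\E)^{1/2}(\sigma\tau\E)^{1/2}\lesssim\sigma^{1/2}\E .$$
Thus
\begin{equation}\label{flux}
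 \int\omega_\rho e(t_2)-\int\omega_\rho e(t_1)=2Z^-(\rho,I)-2Z^+(\rho,I)+O(\sigma^{1/2}\E).
\end{equation}
Taking $\sigma=1$ gives $Z^+\leq Z^-+C\E$. Proposition \ref{incoming} and the
definition of $B$ then imply $B\lesssim K+K^{-1/3}B$ for every $K\geq1$. As $B$ is
finite, we conclude that $B\lesssim1$. Now take $\sigma=\eta^4$ and $K=\eta^{-3}$ in
Proposition \ref{incoming}, and drop $Z^+$ from \eqref{flux}.
\end{proof}

We are ready to derive the contradiction. By the definition of $A$, there are
$t_*\in[0,T]$ and $R_*>0$ with
$$E(t_*,R_*)\geq(1-\delta)\E_*,\qquad\E_*:=\E(R_*).$$
Set $\rho:=L^2R_*$. We take $\delta$ so small that
$(2L^3)^\delta-1+\delta\leq L^{-n-4}$, and we may assume $L\geq8$ and
$L^{-1}\leq\eta$. Then $\E(R)=(1+O(\eta))\E_*$ for $R_*\leq R\leq2L\rho$, and
\begin{equation}\label{noshed}
 \int_{R_*}^{2L\rho}e(t_*,r)\,dr\leq L^{-n-4}\E_* .
\end{equation}
In other words, almost no energy has been left behind at these scales.

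Let $I:=[t_*-\eta^4\tau(\rho),t_*]$. By Corollary \ref{speed},
\begin{equation}\label{persist}
 E(t,4\rho)\geq(1-C\eta)\E_*,\qquad\text{and so}\qquad
 \int_{4\rho}^{8\rho}e(t,r)\,dr\lesssim\eta\E_* ,
\end{equation}
for all $t\in I\cap[0,T]$. On the other hand, \eqref{data} and \eqref{large} give
$E(0,4\rho)\lesssim N_0\rho^\delta\lesssim\eta\E_*$. For small $\eta$ it follows that
$0\notin I$, so $I\subset[0,T]$.

Next we show that there is little mass present. We repeat the proof of
\eqref{hardy} at time $t_*$, treating $[0,R_*]$ and $[R_*,2L\rho]$ separately and
using \eqref{noshed} on the second interval. The kinetic energy gives
$|w|^2\lesssim R_*\E_*+L^{-n-3}\rho\E_*$ on $[0,2L\rho]$, whence
$M(t_*,2L\rho)\lesssim L^{-1}\rho^2\E_*$. Since $\nu\leq n+1$, the potential energy
gives
$$M(t_*,2L\rho)\lesssim R_*^{(\nu+1)/2}\E_*^{1/2}+(L\rho)^{(\nu+1)/2}(L^{-n-4}\E_*)^{1/2}
\lesssim L^{-1}\rho^{(\nu+1)/2}\E_*^{1/2}.$$
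Together these say that $M(t_*,2L\rho)\lesssim L^{-1}\E_*/V^2$. Applying
\eqref{mass-conserv} with $R=L\rho$, we obtain
\begin{equation}\label{lowmass}
 M(t,8\rho)\lesssim L^{-1}\E_*/V^2\qquad\text{for all }t\in I .
\end{equation}

Finally we use \eqref{virial} with $R=4\rho$. By \eqref{persist}, \eqref{lowmass}
and $V\geq1/\rho$, its right-hand side is at least $(2-C\eta)\E_*\geq\E_*$ on $I$,
provided $\eta$ is small. By Cauchy--Schwarz and \eqref{lowmass},
$$\Big|\int r\omega j\,dr\Big|\lesssim\rho\,M(t,8\rho)^{1/2}\E_*^{1/2}\lesssim L^{-1/2}\tau\E_* .$$
Integrating over $I$ gives $\eta^4\lesssim L^{-1/2}$, which is false if $L$ is large
enough depending on $\eta$. Thus \eqref{large} is impossible, and Theorem
\ref{morrey} is proved.

\section{Proof of Theorem \ref{main}}\label{main-sec}

Let $\eps_0\leq1/8$ be the smaller of the exponents $\delta$ given by Theorem
\ref{morrey} for $n=3$ and $n=4$. Let $n,b$ be as in Theorem \ref{main}, so that
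$$\gamma:=\delta-(\nu-3)>0 .$$
From now on constants may depend on $b$. Write $F(u):=|x|^{-b}|u|^2u$ and
$W:=|x|^{-b}|u|^2=2g|w|^2$.

We use Kato's $H^2$ theory in the form of \cite[Theorem 4.8.1]{cazenave}. Suppose
that for some $s<2$ the map $F:H^s\to L^2$ is continuous and bounded on bounded
sets, and that for some $2\leq q<2n/(n-2)$ it is Lipschitz from $L^q$ to $L^{q'}$ on
bounded subsets of $H^s$. Then each $u_0\in H^2$ generates a unique maximal
solution. Moreover $u$ and $u_t$ lie locally in time in every admissible
Strichartz space, and the $H^2$ norm blows up at any finite endpoint of the
lifespan.

These hypotheses hold with $s=7/4$. Indeed, splitting into $|x|\leq1$ and $|x|>1$,
\begin{equation}\label{F}
 \|F(u)\|_{L^2}\lesssim\|u\|_{L^6}^3+\|u\|_{L^{r_n}}^3\lesssim\|u\|_{H^{7/4}}^3,
 \qquad r_3:=54,\quad r_4:=8,
\end{equation}
and similarly for differences. Also $\|u\|_{H^{7/4}}^2$ controls $W$ in $L^2$ when
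$n=3$ and in $L^4$ when $n=4$, so we can take $q=4$ and $q=8/3$ respectively. The
solution is radial by uniqueness. By time reversal it is enough to consider its
forward lifespan $[0,T^*)$. Put $N_1:=2+N(u_0)\lesssim1+\|u_0\|_{H^2}^6$.

Theorem \ref{morrey} gives $|w|^2\lesssim N_1r^{1+\delta}$ (we proved it in the form
$E(t,R)\lesssim N_1R^\delta$). Conservation of mass and energy gives
$|w|^2\lesssim N_1$. Hence
\begin{equation}\label{W}
 W(t,r)\lesssim N_1r^{-2}\min(r^\gamma,r^{-1}).
\end{equation}
We also have the Lin--Strauss Morawetz inequality \cite{ls}
$$\int_0^{T^*}\!\!\int_0^\infty W^2r^{\nu-1}\,drdt\sim
\int_0^{T^*}\!\!\int_{\R^n}|x|^{-b-1}|u|^4\,dxdt
\lesssim\sup_t\|u\|_{L^2}\|\nabla u\|_{L^2}\lesssim N_1 .$$
It is proved with the weight $(\eps^2+|x|^2)^{1/2}$, as in \cite[\S2.3]{tao} but
without the cutoff. The extra term coming from $x\cdot\nabla|x|^{-b}\leq0$ has a
favourable sign.

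Let $\theta>0$ be small, and set $p:=(n+\theta)/2$ and $q:=2p/\theta$, so that
$2/q+n/p=2$. By H\"older's inequality,
$$\int W^pr^{n-1}dr\leq\Big(\int W^2r^{\nu-1}dr\Big)^{\theta/2}
\Big(\int\big(W^{p-\theta}r^{n-\theta\nu/2}\big)^{\frac2{2-\theta}}\frac{dr}r\Big)^{1-\theta/2}.$$
By \eqref{W} the last factor is $O(N_1^C)$ if $\theta$ is small depending on $\gamma$.
Therefore
$$\|W\|_{L^q_tL^p_x([0,T^*)\times\R^n)}\lesssim N_1^C .$$

Both $v=u$ and $v=u_t$ satisfy $|(i\partial_t+\Delta)v|\lesssim W|v|$; for $u_t$ this is
justified by taking difference quotients. The pair
$(q_1,p_1):=(\frac{2q}{q-1},\frac{2p}{p-1})$ is admissible, and
$$\|Wv\|_{L^{q_1'}_tL^{p_1'}_x}\leq\|W\|_{L^q_tL^p_x}\|v\|_{L^{q_1}_tL^{p_1}_x}.$$
We divide $[0,T^*)$ into $O(N_1^C)$ intervals on which $W$ is small in $L^q_tL^p_x$
and apply the Strichartz estimates on each. This gives
\begin{equation}\label{strichartz}
 \|v\|_{L^\infty_tL^2_x}+\|Wv\|_{L^{q_1'}_tL^{p_1'}_x}\leq\exp(CN_1^C)\qquad(v=u,\ u_t).
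\end{equation}

To pass from $u_t$ to $\Delta u$, fix $t$ and let $H:=1+\|u(t)\|_{H^2}$. We claim that
\begin{equation}\label{elliptic}
 \|F(u(t))\|_{L^2}\lesssim N_1^CH^{1-c}
\end{equation}
for some $c>0$. If $n=4$, then $p>2$, and $\|W(t)\|_{L^p}\lesssim N_1$ by \eqref{W}.
The claim follows from H\"older's inequality and the embedding
$H^{4/p}\subset L^{2p/(p-2)}$. If $n=3$, define $R\leq1$ by $R^{\delta/2-1}=H$. We have
$|u|\lesssim N_1r^{(\delta-1)/2}$ and $H^2\subset C^{1/2}$, and so
$|u|\lesssim N_1\max(r,R)^{(\delta-1)/2}$. Consequently
$$\|F(u)\|_{L^2(|x|\leq1)}\lesssim N_1^3R^{3\delta/2-b}=N_1^3R^\gamma H,$$
while the region $|x|>1$ contributes $O(N_1^C)$ by \eqref{W}. This proves
\eqref{elliptic}.

Since $\Delta u=-iu_t+F(u)$, the bounds \eqref{strichartz} and \eqref{elliptic} give
$H\leq\exp(CN_1^C)$. Thus $T^*=\infty$, and the stated estimate holds.

By \eqref{strichartz} and the Strichartz estimates, $e^{-it\Delta}u(t)$ and
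$e^{-it\Delta}u_t(t)$ converge in $L^2$ as $t\to\infty$. Let $u_+\in H^2$ be the first
limit. By interpolation, $u(t)-e^{it\Delta}u_+\to0$ in $H^{7/4}$. The free solution
tends to zero in $L^6\cap L^{r_n}$, so $F(u(t))\to0$ in $L^2$ by \eqref{F}. It follows
that $e^{-it\Delta}\Delta u(t)$ converges in $L^2$ as well, which is scattering in
$H^2$. The proof of Theorem \ref{main} is complete.

\begin{remark}
The argument depends on the non-linearity being cubic, through Lemma
\ref{technical}. We do not know whether Theorem \ref{morrey} holds for other powers.
We also do not know whether radial solutions of \eqref{nls} with $b=0$ and $n=5$
are global; this would follow from Theorem \ref{morrey} only with $\delta>1$, which
our method does not provide.
\end{remark}

\section{Appendix: Proof of Lemma \ref{technical}}

Let $\tilde m\in C_c^\infty(\mathbf C\setminus\{0\})$ be an almost analytic extension
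of $m$ supported in $|\Im z|\leq1$. Thus $\bar\partial\tilde m(z)=O_l(|y|^l)$ for every
$l$, where $y:=\Im z$; see \cite[Chapter 3]{zworski}. For a function $G$ of $z$ write
$$\avg G:=-\frac1\pi\int_{\mathbf C}\bar\partial\tilde m(z)\,G(z)\,dA(z).$$
Let $\Res:=(z-D)^{-1}$. The Cauchy--Pompeiu formula gives
\begin{equation}\label{hs}
 \avg\Res=m(D),\qquad\avg{z^l}=0\quad(l\in\Z).
\end{equation}
The operator $\Res$ is convolution with a kernel which has integral $1/z$ and is
bounded by $e^{-|y||x|}$. We only consider $z$ in the support of $\tilde m$, where
$|z|\sim1$. We write $X\lessapprox Y$ for $X\lesssim|y|^{-C}Y$; such losses disappear
on applying $\avg\cdot$.

\subsection*{The conservation law}
For $y>0$ let $s(t,x)$ be the solution of the Riccati equation
\begin{equation}\label{riccati}
 s'=i(zs-v-\bar vs^2),\qquad\text{that is,}\qquad s=\Res(v+\bar vs^2),
\end{equation}
which vanishes to the left of the support of $v$. For $y<0$ we take the solution
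which vanishes to the right. The estimates in the two cases are mirror images of
each other, and we write them for $y>0$.

The quantity $\Pi:=1-|s|^2$ satisfies
\begin{equation}\label{Pi}
 \Pi'=2y(1-\Pi)+2\Pi\,\Im(\bar vs).
\end{equation}
Solving this linear equation shows that $\Pi>0$. Hence $s$ exists on all of $\R$,
$|s|<1$, and
\begin{equation}\label{Pi-lower}
 \Pi(x)\geq2y\int_{-\infty}^x\exp\Big(-2\int_{x'}^x(y+|v|)\Big)\,dx' .
\end{equation}
Also $|s|'\leq-y|s|+|v|$, so that $|s|\leq e^{-y|\cdot|}*|v|$. The function $s$ is $C^1$
in $t$, because $v\in C^1(J;L^1)$.

Without forcing, the Lax pair would give $s_t=\mathcal V$, where
$$\mathcal V:=(izv+v')-i(z^2+2|v|^2)s+(iz\bar v-\bar v')s^2 .$$
Let $\Gamma:=s_t-\mathcal V$ and $f_*:=f+f^\sharp$. We differentiate \eqref{riccati} in
$t$ and $\mathcal V$ in $x$, and collect powers of $s$. The terms linear in $s$ cancel,
leaving
$$\Gamma'=i(z-2\bar vs)\Gamma+(-iv_t-v''+2|v|^2v)+(-i\bar v_t+\bar v''-2|v|^2\bar v)s^2 .$$
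By the equation for $v$, this says
\begin{equation}\label{Gamma}
 \Gamma'=i(z-2\bar vs)\Gamma-i(f_*+\bar f_*s^2),\quad\text{that is,}\quad
 \Gamma=\Res(f_*+\bar f_*s^2+2\bar vs\Gamma).
\end{equation}
Here $\Gamma$ vanishes to the left of all the supports. A direct computation from
\eqref{riccati} gives
$$\partial_t(\bar vs)+\big((z\bar v+i\bar v')s-|v|^2\big)'=\bar f_*s+\bar v\Gamma .$$
The linear part $s_1:=\Res v$ satisfies the analogous identity
$$\partial_t(\bar vs_1)+\big((z\bar v+i\bar v')s_1-|v|^2\big)'
=\bar f_*s_1+\bar v\Res f_*+2i\big(|v|^2\bar v\Res v-\bar v\Res(|v|^2v)\big).$$
Put $\tilde s:=s-s_1=\Res(\bar vs^2)$. Since \eqref{Gamma} is real-linear in $f_*$, we
can write $\Gamma-\Res f_*=d+d^\sharp$, with $d$ and $d^\sharp$ the contributions of $f$
and $f^\sharp$. We subtract the two identities and integrate against $\varphi$. As
$\varphi f^\sharp=0$ and $\varphi(t_2)=0$, we obtain
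\begin{multline}\label{identity}
 2i\iint\varphi\big(|v|^2\bar v\Res v-\bar v\Res(|v|^2v)\big)
 =\int\varphi\bar v\tilde s\,dx\Big|_{t=t_0}\\
 +\iint\varphi_t\bar v\tilde s+\varphi_x(z\bar v+i\bar v')\tilde s
 +\varphi\big(\bar f\tilde s+\bar vd+\bar vd^\sharp\big).
\end{multline}
By \eqref{hs}, applying $\avg\cdot$ to the left-hand side produces $2i$ times the
integral in the lemma. To estimate the right-hand side we separate the cubic parts
$$s_3:=\Res(\bar vs_1^2),\qquad d_3:=\Res(\bar fs_1^2+2\bar vs_1\Res f)$$
of $\tilde s$ and $d$ from the remainders.

\subsection*{The remainders}
For a function $k$ on $\R$ define the local average
$$[k]_q(x):=\Big(\int\frac{|k(x')|^q}{1+|x-x'|^2}\,dx'\Big)^{1/q}.$$
Then $\|[k]_q\|_{L^q}\sim\|k\|_{L^q}$ and $[k]_q(x')\lesssim(1+|x-x'|^2)[k]_q(x)$.
Moreover, by H\"older's inequality,
$$\int e^{-y|x-x'|}(1+|x-x'|)^C|k(x')|\,dx'\lessapprox[k]_q(x).$$
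Consequently, if a function is bounded by $|k|$ times a product of local averages,
then its image under $\Res$ is $\lessapprox[k]_q$ times the same product. The factors
$\min(U,1)$ and $1+U$ below may be treated in the same way as local averages.

Let $U:=[v]_6$ and $F:=[f]_{18/7}$. We have $|s_1|\lessapprox U$ and
$|s|\lessapprox\min(U,1)$, and so $|\tilde s|\lessapprox U\min(U,1)^2$. Since
$\tilde s-s_3=\Res(\bar v\tilde s(s+s_1))$, we get
\begin{equation}\label{s-rem}
 |\tilde s-s_3|\lessapprox\min(U^3,U^5)\leq U^{11/3}.
\end{equation}

Next we bound $\Gamma$, first for the forcing $f$ alone. For $\ell\leq1$ we have
$\int_{x-\ell}^x|v|\lesssim\ell^{5/6}U(x)$. Taking $\ell=(1+U(x))^{-6/5}$ in
\eqref{Pi-lower} gives $1/\Pi\lessapprox(1+U)^{6/5}$. By \eqref{Pi} we have
$2\Im(\bar vs)\leq(\log\Pi)'$. Hence the propagator of \eqref{Gamma} obeys
$$\Big|\exp\Big(i\int_{x'}^x(z-2\bar vs)\Big)\Big|\leq\frac{e^{-y(x-x')}}{\Pi(x')}
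\qquad(x'\leq x),$$
and therefore $|\Gamma|\lessapprox(1+U)^{6/5}F$. Where $U\geq1$ we use
$d=\Gamma-\Res f$, and where $U\leq1$ we use $d=\Res(\bar fs^2+2\bar vs\Gamma)$. In both
cases we find that $|d|\lessapprox U^2F$. Clearly also $|d_3|\lessapprox U^2F$. On the
other hand,
$$d-d_3=\Res\big(\bar f\tilde s(s+s_1)+2\bar v\tilde s\Res f+2\bar vsd\big),$$
which is $\lessapprox U^4F$. Thus
\begin{equation}\label{d-rem}
 |d-d_3|\lessapprox\min(U^2,U^4)F\leq U^{8/3}F .
\end{equation}
The proof of the bound for $d$ applies to $d^\sharp$, with $F$ replaced by the function
$(1+\operatorname{dist}(x,\operatorname{supp}f^\sharp))^{-1}[f^\sharp]_2$, which has the
same two properties of slow variation and domination. Hence
\begin{equation}\label{far}
 |d^\sharp|\lessapprox hU^2[f^\sharp]_2\qquad\text{on the support of }\varphi .
\end{equation}

Let $k$ denote $v'$ or $f/h$. By \eqref{s-rem}--\eqref{far}, the remainders
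contribute to the double integral in \eqref{identity} an amount
$$\lessapprox h\iint|v|U^5+|k|U^{11/3}+|v|U^{8/3}[k]_{18/7}+|v|U^2[f^\sharp]_2 .$$
Since $\frac7{18}+\frac{11}{18}=1$, H\"older's inequality bounds this by
$h(\lambda+\lambda^{11/18}+\lambda^{1/2})\Omega$, which is acceptable.

\subsection*{The quartic terms}
Call $G(z,t,x)$ a \emph{quartic term} if it is a power of $z$ times an expression
formed, by multiplication and by applications of $\Res$, from three copies of $v$
or $\bar v$ and one copy of $k$ or $\bar k$. We claim that
\begin{equation}\label{quartic-bound}
 \|\avg G\|_{L^1(J\times\R)}\lesssim\lambda^{5/12}\Omega .
\end{equation}
Writing out the convolutions expresses $G$ as an integral, against exponentially
decaying kernels, of products of spatial translates of the four factors. If we
remove the translations, we obtain a power of $z$ times a function independent of
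$z$, and this is annihilated by \eqref{hs}. So it suffices to estimate the effect of
removing the translations one at a time. For the translation $T_\ell$ by $\ell$,
$$\|T_\ell k-k\|_{L^2}\lesssim|\ell|^{1/2}\|k\|_{L^2_t\dot H^{1/2}_x},\qquad
\|T_\ell v-v\|_{L^{18/5}}\lesssim|\ell|^{1/2}\|v\|_{L^6}^{1/2}\|v'\|_{L^{18/7}}^{1/2}.$$
By H\"older's inequality, each step changes the product in $L^1$ by
$$\lesssim|\ell|^{1/2}\Big(\|v\|_{L^6}^3\|k\|_{L^2_t\dot H^{1/2}_x}
+\|v\|_{L^6}^{5/2}\|v'\|_{L^{18/7}}^{1/2}\|k\|_{L^{18/7}}\Big)
\lesssim|\ell|^{1/2}\lambda^{5/12}\Omega .$$
Integrating against the kernels proves \eqref{quartic-bound}.

The expressions $\bar v's_3$, $h^{-1}\bar fs_3$ and $h^{-1}\bar vd_3$ are sums of quartic
terms. From the identity $\Res=z^{-1}-iz^{-1}\Res\partial_x$ we have
$$s_3-z^{-3}|v|^2v=-iz^{-2}\bar v(s_1+z^{-1}v)\Res v'
-iz^{-1}\Res(\bar v's_1^2+2\bar vs_1\Res v').$$
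So $\bar vs_3$ and $z\bar vs_3$ are sums of quartic terms and of $z^{-3}|v|^4$ or
$z^{-2}|v|^4$, and the latter are annihilated by \eqref{hs}. The weights $\varphi_t$,
$\varphi_x$ and $h\varphi$ are $O(h)$ and do not depend on $z$. Thus, after applying
$\avg\cdot$, the double integral on the right of \eqref{identity} is
$O(h\lambda^{1/3}\Omega)$.

It remains to bound the term at $t=t_0$, which vanishes if $\varphi(t_0)=0$. From
$|s|\leq e^{-y|\cdot|}*|v|$ and Young's inequality we have
$\|\bar v\tilde s\|_{L^1_x}\lessapprox\|v\|_{L^4_x}^4$. Alternatively, the last display
and \eqref{s-rem} give
$$\|\bar v\tilde s-z^{-3}|v|^4\|_{L^1_x}\lessapprox\|v\|_{L^6_x}^3\|v'\|_{L^2_x}+\|v\|_{L^6_x}^6 .$$
By \eqref{hs}, this term therefore contributes $O(\mathcal B)$. This proves Lemma
\ref{technical}.

\end{document}
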